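\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\ty}{\tilde{y}}

\title[Generic rigidity for Anosov endomorphisms]{Anosov endomorphisms in any dimension:\\ Unstable webs and generic rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 37C15; Secondary: 37D20, 37C20.}
\keywords{Non-invertible dynamics, Smooth conjugacy, Webs of foliations.}

\begin{document}

\begin{abstract}
We prove that the topological conjugacy class of a generic non-invertible, non-expanding Anosov endomorphism determines its smooth conjugacy class. Among the transitive such maps of any closed manifold there is a $C^1$-open and $C^\infty$-dense set, with complement of infinite codimension, on which every topological conjugacy to an Anosov endomorphism is a $C^\infty$ diffeomorphism. Nothing is assumed about periodic data, the homotopy class, or closeness to a linear map. The set is explicit: the unstable directions at some point must span the tangent space and have trivial intersection. The first condition alone makes every conjugacy smooth along stable leaves.
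\end{abstract}

\maketitle

\section{Introduction}

This paper is about \emph{topological rigidity}: situations in which a homeomorphism that conjugates two smooth maps has to be smooth. We show that this is the typical situation for Anosov endomorphisms that are neither invertible nor expanding.

Anosov diffeomorphisms and expanding maps behave in the opposite way. They are structurally stable, and a perturbation can change the multipliers of a periodic point, so the conjugacy is usually only H\"older continuous. To obtain smoothness one assumes that periodic data agree, as in \cite{dlL,GRH}.

The remaining Anosov endomorphisms are not structurally stable \cite{MP,Prz}. The unstable direction at a point depends on the choice of a past orbit, and a conjugacy has to respect all these choices at once. A map is \emph{special} if the unstable direction does not depend on the past. On tori, the special maps are exactly those conjugate to their linearization \cite{MoT}. Cantarino and Var\~ao \cite{CV} proved that a conjugacy between Anosov endomorphisms of $\T^2$ is smooth if it preserves the Lyapunov exponents of periodic points. They asked when two non-special Anosov endomorphisms of $\T^d$ are topologically conjugate. Our answer is that, generically, this happens only when they are smoothly conjugate.

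Let $M$ be a closed connected manifold. We write $\mathcal A(M)$ for the set of transitive, non-invertible $C^\infty$ Anosov endomorphisms of $M$ with nontrivial stable bundle. On tori transitivity is automatic \cite{AH}.

\begin{maintheorem}\label{teo:a}
There is a $C^1$-open and $C^\infty$-dense set $\mathcal U\subset\mathcal A(M)$ with the following property. If $f\in\mathcal U$, and a homeomorphism $h:M\to M'$ conjugates $f$ to a $C^\infty$ Anosov endomorphism $g$ of a closed manifold $M'$, then $h$ is a $C^\infty$ diffeomorphism.
\end{maintheorem}

The map $g$ need not be generic or close to $f$, and $h$ need not be homotopic to the identity.

The closest earlier result is due to Gu and Shi \cite{GS}. They showed that two homotopic non-invertible Anosov maps of $\T^2$ are conjugate if and only if their stable exponents agree at corresponding periodic points, and that the conjugacy is then smooth along stable leaves. The same holds on $\T^d$ for irreducible maps with one-dimensional stable bundle. For smoothness of the conjugacy on all of $\T^2$ they assume that the periodic Jacobians agree. Conjugacies to a linear map had been treated by An, Gan, Gu and Shi \cite{AGGS}, who also allow a larger stable bundle for perturbations of irreducible linear maps with simple real stable spectrum. There are versions for nilmanifolds \cite{GL} and for maps of $\T^2$ derived from Anosov \cite{GX}. Without a hypothesis on periodic data, these works give regularity in the stable direction only. For three-dimensional Anosov flows, a generic local rigidity theorem in a similar spirit is proved in \cite{GLR}.

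By Theorem \ref{teo:a}, smooth invariants become topological ones.

\begin{corollary}
Let $f\in\mathcal U$ be conjugate by $h$ to a $C^\infty$ Anosov endomorphism $g$. Then $Df^n_p$ and $Dg^n_{h(p)}$ are conjugate linear maps whenever $f^n(p)=p$, and $f$ preserves a smooth volume if and only if $g$ does.
\end{corollary}

To describe $\mathcal U$, let $E^u(\tx)\subset T_xM$ be the unstable direction given by a past $\tx$ of $x$, and put
$$S_f(x)=\sum_{\tx}E^u(\tx),\qquad K_f(x)=\bigcap_{\tx}E^u(\tx),$$
where $\tx$ runs over all pasts of $x$. We call $f$ \emph{$u$-spanning} if $S_f(x)=T_xM$ at some point. We call $f$ \emph{totally non-special} if, in addition, $K_f$ is zero at some point. The set $\mathcal U$ consists of the totally non-special maps.

\begin{maintheorem}\label{teo:b}
Let $h$ be a topological conjugacy from $f\in\mathcal A(M)$ to a $C^\infty$ Anosov endomorphism $g$ of a closed manifold.
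\begin{enumerate}
\item If $f$ is $u$-spanning, then $h$ restricts to a $C^\infty$ diffeomorphism between corresponding stable leaves, with uniformly bounded derivatives of each order.
\item If $f$ is totally non-special, then $h$ is a $C^\infty$ diffeomorphism.
\end{enumerate}
\end{maintheorem}

When $\dim E^s=1$, every non-special map is $u$-spanning. So item (1) extends the non-special case of the regularity theorem of \cite{GS}, for $C^\infty$ maps, to stable bundles of any dimension and without irreducibility. On $\T^2$ every non-special map is totally non-special. Hence the examples sought in \cite{CV}, of conjugate non-special maps of $\T^2$ with a conjugacy that is not $C^1$, do not exist among $C^\infty$ maps.

Special maps show that Theorem \ref{teo:a} needs an exceptional set. The next result says that this set has infinite codimension.

\begin{maintheorem}\label{teo:c}
For every $m\ge0$, every $C^\infty$ family $(f_t)_{t\in[0,1]^m}$ in $\mathcal A(M)$ can be $C^\infty$-approximated by families all of whose members are totally non-special.
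\end{maintheorem}

We do not classify the exceptional maps. Products show that some non-special maps are not rigid (Subsection \ref{sec:examples}), and our method leaves the following open.

\smallskip
\noindent\textbf{Question:} Is the conclusion of Theorem \ref{teo:a} true for every non-special Anosov endomorphism of $\T^d$ with irreducible linearization?

\subsection{Structure of the paper and comments on the results}

Section \ref{sec:prelim} collects the background. Theorem \ref{teo:b} is proved in Section \ref{sec:proofb}, in three steps.

Different pasts give different local unstable foliations, and $h$ preserves the web that they form. Gu and Shi \cite{GS} used these foliations through their notion of $u$-accessibility. We use them as an overdetermined elliptic system for $h$. It is classical that homeomorphisms preserving suitable webs of \emph{smooth} foliations are smooth \cite{DJ}, but our foliations are only H\"older, with smooth leaves. The first step, Proposition \ref{prop:web}, is a regularity result for this setting. It is a nonlinear relative of Journ\'e's lemma \cite{J} in which no smoothness of the map along the leaves is assumed. Its proof adapts Simon's derivation of Schauder estimates by scaling \cite{Si}.

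The second step checks ellipticity near one well-chosen point. The third spreads the regularity to the whole manifold by a contraction estimate for derivatives of high order. This resembles de la Llave's bootstrap \cite{dlL}, and it is the reason we work with $C^\infty$ maps. No step uses bunching, dominated splittings or a linear model.

Section \ref{sec:proofac} proves Theorems \ref{teo:a} and \ref{teo:c}. Moving unstable directions by changing the derivative at a preimage is an idea of Przytycki \cite{Prz}. The parameter count is in the spirit of Tsujii's transversality arguments \cite{Ts}.

\section{Preliminary concepts}\label{sec:prelim}

\subsection{Inverse limit space}

Let $f:M\to M$ be a local diffeomorphism, hence a finite covering, and let $d=\dim M$. The \emph{inverse limit} $M^f$ is the compact space of sequences $\tx=(x_n)_{n\in\mathbb Z}$ with $f(x_n)=x_{n+1}$. The shift $\tilde f$ is a homeomorphism of $M^f$. A \emph{past} of $x$ is an element of $M^f$ with $x_0=x$. A \emph{cylinder} is the set of pasts of $x$ with a prescribed value of $x_{-n}$. Cylinders form a basis for the topology on the pasts of $x$.

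If $f$ is transitive, then points with dense forward orbit are dense, and every nonempty forward invariant open set is dense.

\subsection{Anosov endomorphisms: Some properties}

\begin{definition}[\cite{Prz}]
A local diffeomorphism $f$ is an \emph{Anosov endomorphism} if along each $\tx\in M^f$ there is an invariant splitting $T_{x_0}M=E^s(\tx)\oplus E^u(\tx)$ such that $Df$ contracts $E^s$ and expands $E^u$ exponentially, with constants independent of $\tx$.
\end{definition}

We use the following standard facts about a $C^\infty$ Anosov endomorphism; see \cite{MP,Prz,QXZ}.

\smallskip
\noindent\textbf{(F1)} The splitting is continuous on $M^f$, and $E^s(\tx)$ depends only on $x_0$. There is a Riemannian metric in which $Df|_{E^s}$ and $(Df|_{E^u})^{-1}$ have norm at most $\lambda_0<1$.

\smallskip
\noindent\textbf{(F2)} For $\sigma\in\{s,u\}$, the local manifold $W^\sigma_{loc}(\tx)$ is the image of a ball of fixed radius in $E^\sigma(\tx)$ under a map $\theta_{\tx}(v)=\exp_{x_0}(v+\chi_{\tx}(v))$. Here $\chi_{\tx}$ takes values in the complementary space, vanishes at $0$ together with its derivative, and depends continuously on $\tx$ in every $C^k$ topology. The stable manifold consists of the points whose forward orbit stays near that of $x_0$, and it depends only on $x_0$. The unstable manifold consists of the points having a past that stays near $\tx$. If $y$ is close to $x_0$, then $W^u_{loc}(\tx)$ meets $W^s_{loc}(y)$ at a point close to both.

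\smallskip
\noindent\textbf{(F3)} A lift $F$ of $f$ to the universal cover is an Anosov diffeomorphism with uniform bounds. A lift $\bar x$ of a point $x$ determines a past of $x$, the projection of its $F$-orbit. It also determines a \emph{branch foliation} of a neighborhood of $x$, the projection of the unstable foliation of $F$ near $\bar x$. The plaques are local unstable manifolds. We need three properties.
\begin{itemize}
\item The pasts given by lifts are dense among the pasts of $x$. Indeed, one can lift a prescribed $x_{-n}$ and apply $F^n$.
\item A $C^1$ curve tangent to a branch foliation stays in one plaque, because the length of its lift tends to zero under $F^{-n}$.
\item The plaque through $y$ depends continuously on $y$ in every $C^k$ topology, and H\"older continuously in the $C^0$ topology. For the latter, two points at distance $\delta$ stay close for $c\log(1/\delta)$ backward iterates of $F$, and the graph transform is a uniform contraction.
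\end{itemize}

\smallskip
\noindent\textbf{(F4)} Let $V$ be a smooth subbundle complementary to $E^s$. By the cone criterion, there are a $C^1$ neighborhood $\mathcal N$ of $f$ and constants $C>0$, $0<\vartheta<1$ such that every $f'\in\mathcal N$ is Anosov and
\begin{equation}\label{eq:cone}
\operatorname{dist}\big(E^u_{f'}(\tx),\,D(f')^n\,V(x_{-n})\big)\le C\vartheta^n\qquad(\tx\in M^{f'},\ n\ge0).
\end{equation}
For $f'$ close to $f$ the two shifts are conjugate. In particular $\mathcal A(M)$ is $C^1$-open.

\begin{lemma}\label{lem:generic}
Let $f$ be transitive. The set where $\dim S_f$ is maximal and the set where $\dim K_f$ is minimal are open and dense.
\end{lemma}

\begin{proof}
By (F1) and (F3), $S_f(x)$ is the sum, and $K_f(x)$ the intersection, of the tangent spaces at $x$ of finitely many branch foliations. So $\dim S_f$ is lower semicontinuous and $\dim K_f$ is upper semicontinuous, and both sets are open. They are forward invariant, because $Df\,S_f(x)\subset S_f(f(x))$ and $K_f(f(x))\subset Df\,K_f(x)$. Hence they are dense.
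\end{proof}

\subsection{Conjugacy}\label{sec:conj}

Let $h\circ f=g\circ h$, where $f$ and $g$ are Anosov endomorphisms and $h$ is a homeomorphism. Then $h$ induces a bijection between the pasts of $x$ and those of $h(x)$. By (F2), $h$ and $h^{-1}$ send small stable and unstable discs into the corresponding local manifolds.

Fix lifts $F$ of $f$ and $H$ of $h$, and use $HFH^{-1}$ as the lift of $g$. Then $h$ sends the branch foliation given by $\bar x$ to the branch foliation given by $H(\bar x)$.

\begin{lemma}\label{lem:holder}
The conjugacy $h$ is H\"older continuous.
\end{lemma}

\begin{proof}
By hyperbolicity there are $\varepsilon,C>0$ and $\lambda<1$ with the following property: if two orbits of $g$ are $\varepsilon$-close at all times $|j|\le n$, then they are $C\lambda^n$-close at time $0$. Let $\operatorname{dist}(x,x')=\delta$ be small. Choose a past of $x$, and use the same local inverse branches to choose a past of $x'$. For $|j|\le n=\lfloor c\log(1/\delta)\rfloor$ the two orbits are so close that their images under $h$ are $\varepsilon$-close, where $c>0$ is a constant. Hence $\operatorname{dist}(h(x),h(x'))\le C\lambda^n$.
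\end{proof}

\subsection{Regularity criteria}

\begin{theorem}[Journ\'e \cite{J}]\label{teo:journe}
A function that is uniformly $C^\infty$ along two transverse continuous foliations with uniformly $C^\infty$ leaves is $C^\infty$.
\end{theorem}

Fix a non-integer $\beta'>0$ and let $k=\lfloor\beta'\rfloor$. For a continuous map $\psi$ with values in $\R^p$, set
$$\mathcal E_\psi(x,r)=\min_{\deg P\le k}\ \|\psi-P\|_{C^0(B(x,r))},$$
where $P$ is a polynomial map and $B(x,r)$ is a closed ball in $\R^d$.

\begin{theorem}[Campanato \cite{Ca}]\label{teo:camp}
If $\mathcal E_\psi(x,r)=O(r^{\beta'})$ locally uniformly in $x$, then $\psi$ is locally $C^{\beta'}$.
\end{theorem}

\begin{lemma}\label{lem:compact}
Let $0<\beta<\beta'$ and $R_n\to\infty$. Let $\psi_n$ be continuous on $B(0,2R_n)$, with $|\psi_n|\le1$ on $B(0,1)$ and
$$\mathcal E_{\psi_n}(z,\rho)\le C\max(\rho^\beta,\rho^{\beta'})\qquad\text{for }|z|,\rho\le R_n.$$
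Then a subsequence converges locally uniformly to a map $\psi$ with $|\psi(z)|=O((1+|z|)^{\beta'})$.
\end{lemma}

\begin{proof}
Let $P_{z,\rho}$ be a best approximation of $\psi_n$ on $B(z,\rho)$. For $j\ge0$, the difference $P_{0,2^{j+1}}-P_{0,2^j}$ is $O(2^{j\beta'})$ on $B(0,2^j)$. So it is $O(2^{j\beta'}2^{(l-j)k})$ on $B(0,2^l)$ for $l\ge j$. Since $k<\beta'$, summing over $j$ gives $|\psi_n|=O(2^{l\beta'})$ on $B(0,2^l)$ whenever $2^l\le R_n$.

Now let $z$ lie in a fixed compact set, so that $P_{z,1}$ has bounded coefficients. For $\rho\le1$, the gradient of $P_{z,\rho}-P_{z,\rho/2}$ is $O(\rho^{\beta-1})$ on $B(z,\rho/2)$. Put $\alpha=\min(\beta,1/2)$. Summing over dyadic radii gives $|\nabla P_{z,\rho}|=O(\rho^{\alpha-1})$ on $B(z,\rho)$ for dyadic $\rho$. So $\psi_n$ has oscillation $O(\rho^\alpha)$ on $B(z,\rho)$, and the Arzel\`a--Ascoli theorem applies.
\end{proof}

\section{Proof of Theorem \ref{teo:b}}\label{sec:proofb}

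\subsection{Maps that preserve a web}

The next result involves no dynamics. It concerns a map that sends certain smooth curves into certain smooth hypersurfaces. The curves and hypersurfaces are not assumed to vary smoothly.

\begin{proposition}\label{prop:web}
Let $\Omega\subset\R^d$ be a neighborhood of $x_0$, let $\varphi:\Omega\to\R^p$ be H\"older continuous, and let $\delta>0$. For each $x\in\Omega$ and each $i$ in a finite set, suppose given a $C^\infty$ curve $\gamma_{i,x}:(-\delta,\delta)\to\R^d$ with $\gamma_{i,x}(0)=x$, and a $C^\infty$ function $G_{i,x}:B(\varphi(x),\delta)\to\R$. Assume that:
\begin{enumerate}
\item[(a)] $G_{i,x}(\varphi(\gamma_{i,x}(t)))=0$ whenever the left side is defined;
\item[(b)] the derivatives of each order of $\gamma_{i,x}$ and $G_{i,x}$ are bounded independently of $x$;
\item[(c)] $w_i(x)=\gamma_{i,x}'(0)$ and $e_i(x)=DG_{i,x}(\varphi(x))$ are continuous in $x$;
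\item[(d)] for all nonzero $\xi\in(\R^d)^*$ and $v\in\R^p$ there is $i$ with $\xi(w_i(x_0))\ne0$ and $e_i(x_0)v\ne0$.
\end{enumerate}
Then $\varphi$ is $C^\infty$ near $x_0$.
\end{proposition}

\begin{proof}
Condition (d) says that $\sum_i\xi(w_i)^2(e_iv)^2$ is positive on a product of spheres. So we can shrink $\Omega$ to an open set on which it holds at every point. It suffices to prove the following, and then iterate:
\begin{quote}
if $\varphi$ is locally $C^\beta$ on $\Omega$ and $\beta<\beta'\le\beta+\min(\beta,1)$, with $\beta,\beta'$ positive non-integers, then $\varphi$ is locally $C^{\beta'}$ on $\Omega$.
\end{quote}
Let $k=\lfloor\beta'\rfloor$.

\smallskip
\emph{Step 1: rescaling.} Fix a closed ball $B\subset\Omega$ of radius at most $1$, and let $d(x)$ be the distance from $x$ to $\partial B$. For $\varepsilon>0$ put $\omega_\varepsilon(t)=t^{\beta'}+\varepsilon t^\beta$ and
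$$\Lambda_\varepsilon=\sup\left\{\frac{\mathcal E_\varphi(x,r)}{\omega_\varepsilon(r/d(x))}\ :\ x\in B,\ 0<r\le d(x)\right\}.$$
This is finite, since Taylor's formula gives $\mathcal E_\varphi(x,r)\le Cr^\beta$. If $\Lambda_\varepsilon$ stays bounded as $\varepsilon\to0$, then Theorem \ref{teo:camp} shows that $\varphi$ is $C^{\beta'}$ inside $B$.

Suppose instead that $\Lambda_{\varepsilon_n}\to\infty$. Choose $x_n$ and $r_n$, with $t_n=r_n/d(x_n)$, such that
$$\eta_n:=\mathcal E_\varphi(x_n,r_n)\ge\tfrac12\Lambda_{\varepsilon_n}\omega_{\varepsilon_n}(t_n).$$
We have $\eta_n\le Cr_n^\beta$ and $\omega_{\varepsilon_n}(t_n)\ge t_n^{\beta'}\ge r_n^{\beta'}$. Therefore
\begin{equation}\label{eq:scales}
t_n\to0,\qquad r_n\to0,\qquad \eta_n\to0,\qquad r_n^{\beta'}=o(\eta_n).
\end{equation}
We may assume that $x_n\to x_\infty\in B$. Let $P_n$ be a best approximation of $\varphi$ on $B(x_n,r_n)$, and set
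$$\psi_n(z)=\eta_n^{-1}(\varphi-P_n)(x_n+r_nz),\qquad |z|\le1/t_n.$$
Then $|\psi_n|\le1$ on $B(0,1)$ and $\mathcal E_{\psi_n}(0,1)=1$. If $|z|,\rho\le1/(2t_n)$, then $d(x_n+r_nz)\ge d(x_n)/2\ge r_n\rho$, and so
$$\mathcal E_{\psi_n}(z,\rho)\le\eta_n^{-1}\Lambda_{\varepsilon_n}\omega_{\varepsilon_n}(2\rho t_n)\le2\max\big((2\rho)^\beta,(2\rho)^{\beta'}\big).$$
By Lemma \ref{lem:compact}, a subsequence converges locally uniformly to a map $\psi:\R^d\to\R^p$ with
\begin{equation}\label{eq:limit}
\mathcal E_\psi(0,1)=1,\qquad|\psi(z)|=O((1+|z|)^{\beta'}).
\end{equation}

\emph{Step 2: the limit equations.} Fix $i$ and $z\in\R^d$, and write $w=w_i(x_\infty)$ and $e=e_i(x_\infty)$. We claim that $t\mapsto e\psi(z+tw)$ is a polynomial of degree at most $k$. In the estimates below, $t$ ranges over a fixed bounded interval.

Let $\gamma_n$ and $G_n$ be the curve and the function with index $i$ at the point $x_n+r_nz$. Put
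$$z_n(t)=\frac{\gamma_n(r_nt)-x_n}{r_n},\qquad p_n(t)=P_n(\gamma_n(r_nt)),\qquad q_n=G_n\circ p_n.$$
By (b) and (c), $z_n(t)\to z+tw$ uniformly, and $z_n^{(j)}=O(r_n^{j-1})$ for $j\ge1$. By definition,
$$\varphi(\gamma_n(r_nt))=p_n(t)+\eta_n\psi_n(z_n(t)).$$
Both this point and $p_n(t)$ lie within $o(1)$ of $\varphi(x_n+r_nz)$. So (a), (b), (c) and the mean value theorem give
$$0=q_n(t)+\eta_n\,(e+o(1))\,\psi_n(z_n(t)).$$
Hence $q_n/\eta_n$ converges uniformly to $-e\psi(z+tw)$. By \eqref{eq:scales}, the claim will follow from the estimate
\begin{equation}\label{eq:qn}
q_n^{(k+1)}=O(r_n^{\beta'}).
\end{equation}

Let $T_n$ be the Taylor polynomial of $\varphi$ at $x_n$ of degree $\lfloor\beta\rfloor$. Its coefficients are bounded. The polynomial $Q_n(\zeta)=(P_n-T_n)(x_n+r_n\zeta)$ has degree at most $k$ and is $O(r_n^\beta)$ on the unit ball, so its coefficients are $O(r_n^\beta)$. We have
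$$p_n(t)=T_n(\gamma_n(r_nt))+Q_n(z_n(t)).$$
The $j$th derivative of the first term is $O(r_n^j)$, and that of the second is $O(r_n^\beta)$. For $j=k+1$ the second bound improves to $O(r_n^{\beta+1})$. Indeed $D^{k+1}Q_n=0$, so every remaining term of the chain rule contains a derivative of $z_n$ of order at least two. Thus
$$p_n^{(j)}=O(r_n^{\min(j,\beta)})\quad(1\le j\le k),\qquad p_n^{(k+1)}=O(r_n^{\min(k+1,\beta+1)}).$$
The derivative $q_n^{(k+1)}$ is the sum of $DG_n\,p_n^{(k+1)}$ and of terms $D^lG_n(p_n^{(j_1)},\dots,p_n^{(j_l)})$ with $l\ge2$ and $j_1+\dots+j_l=k+1$. Such a term is $O(r_n^{k+1})$ if all $j_a$ are less than $\beta$, and $O(r_n^{\beta+\min(\beta,1)})$ otherwise. All these exponents are at least $\beta'$. This proves \eqref{eq:qn} and the claim.

\smallskip
\emph{Step 3: a Liouville argument.} By \eqref{eq:limit}, $\psi$ is a tempered distribution. By Step 2, its Fourier transform satisfies
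$$\xi(w_i(x_\infty))^{k+1}\;e_i(x_\infty)\widehat\psi=0\qquad\text{for every }i.$$
Let $\xi_0\ne0$. Near $\xi_0$ we get $e_i(x_\infty)\widehat\psi=0$ for every $i$ with $\xi_0(w_i(x_\infty))\ne0$. By (d), these covectors span $(\R^p)^*$. So $\widehat\psi$ is supported at the origin, and $\psi$ is a polynomial. The growth bound in \eqref{eq:limit} shows that its degree is at most $k$. This contradicts $\mathcal E_\psi(0,1)=1$.
\end{proof}

\subsection{Smoothness near one point}

Let $f,g,h$ be as in Theorem \ref{teo:b}, with $f$ $u$-spanning. Note that $g$ is transitive. Let $\ell$ be the minimum of $\dim K_g$.

Given lifts $\bar x_1,\dots,\bar x_N$ of a point $x_0$, let $\mathcal W_j$ be their branch foliations near $x_0$. Let $\mathcal W'_j$ be the corresponding branch foliations of $g$ near $y_0=h(x_0)$, as in Subsection \ref{sec:conj}. Write $E_j$ and $E_j'$ for their tangent spaces at $x_0$ and $y_0$.

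\begin{lemma}\label{lem:elliptic}
The point $x_0$ and its lifts can be chosen so that $\dim K_g(y_0)=\ell$ and
\begin{equation}\label{eq:elliptic}
\bigcap_{j\,:\ \xi|_{E_j}\ne0}E'_j=K_g(y_0)\qquad\text{for every nonzero }\xi\in T^*_{x_0}M.
\end{equation}
If $f$ is totally non-special, we can also require that $\bigcap_jE_j=\{0\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:generic}, the set $Z=\{x:\dim K_g(h(x))>\ell\}$ is compact and nowhere dense. So is each $f^n(Z)$, since $f^n$ is a local diffeomorphism. By Baire's theorem and Lemma \ref{lem:generic}, there is $x_0\notin\bigcup_{n\ge0}f^n(Z)$ at which $S_f(x_0)=T_{x_0}M$ and $\dim K_f$ is minimal.

Let $\xi\ne0$. Some past $\tx$ of $x_0$ satisfies $\xi|_{E^u(\tx)}\ne0$. By continuity, the same holds for all pasts in the cylinder defined by $x_{-n}$, for some $n$. The corresponding unstable directions of $g$ have intersection $Dg^n K_g(h(x_{-n}))$. This space contains $K_g(y_0)$, and it has dimension $\ell$ because $x_{-n}\notin Z$. So it equals $K_g(y_0)$.

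The pasts given by lifts are dense in the cylinder, so finitely many of them already have this intersection. These lifts give \eqref{eq:elliptic} for all covectors near $\xi$. Adding more lifts preserves \eqref{eq:elliptic}, since every $E'_j$ contains $K_g(y_0)$. So compactness of the unit sphere gives the first assertion. If $f$ is totally non-special, then $K_f(x_0)=\{0\}$, and we add finitely many lifts that realize this intersection.
\end{proof}

Fix these choices. At points $y$ near $y_0$, the intersection of the tangent spaces of the $\mathcal W_j'$ has dimension at most $\ell$ and contains $K_g(y)$. So it equals $K_g(y)$, and $K_g$ is a continuous distribution of dimension $\ell$ near $y_0$.

The space $K_g(y_0)$ meets $E^s(y_0)$ trivially. So there are smooth coordinates in $\R^\ell\times\R^{d-\ell}$, centered at $y_0$, such that $K_g(y_0)=\R^\ell\times\{0\}$ and $\Sigma=\{0\}\times\R^{d-\ell}$ contains a stable disc around $y_0$.

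For $y$ near $y_0$, the plaque of $\mathcal W'_j$ through $y$ is a graph over $E_j'$. Subtracting the graphing function from the transverse coordinates gives a submersion $G_{j,y}$, defined on a fixed ball around $y_0$, whose zero set is this plaque. By (F3), $y\mapsto G_{j,y}$ is continuous in every $C^k$ topology and H\"older continuous in the $C^0$ topology.

\begin{lemma}\label{lem:projection}
There is a H\"older continuous map $\Pi$ from a neighborhood of $y_0$ to $\Sigma$ that is the identity on $\Sigma$, and such that $\Pi(y)$ lies on the plaque of $\mathcal W'_j$ through $y$ for every $j$.
\end{lemma}

\begin{proof}
Let $y=(a,b)$ be near the origin. Let $X$ be the continuous vector field tangent to $K_g$ whose first component is the constant $-a$. By Peano's theorem, $X$ has an integral curve that starts at $y$, stays within $O(|y|)$ of the origin, and reaches $\Sigma$ at time $1$. The curve is tangent to every $\mathcal W_j'$, so by (F3) it lies in all the plaques through $y$. Let $\Pi(y)$ be its endpoint. If $y\in\Sigma$, then $X=0$ and $\Pi(y)=y$.

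Put $G_y=(G_{1,y},\dots,G_{N,y})$, so that $G_y(\Pi(y))=0$. The kernel of $DG_{y_0}(y_0)$ is $K_g(y_0)$, which is complementary to $\Sigma$. Hence there is $c>0$ with $|G_y(z)-G_y(z')|\ge c|z-z'|$ for all $y$ and all $z,z'\in\Sigma$ near the origin. It follows that
$$c\,|\Pi(y)-\Pi(y')|\le|G_y(\Pi(y'))|=|G_y(\Pi(y'))-G_{y'}(\Pi(y'))|\le\|G_y-G_{y'}\|_{C^0}.$$
So $\Pi$ is H\"older continuous.
\end{proof}

\begin{proposition}\label{prop:local}
The conjugacy $h$ is $C^\infty$ on a stable disc around $x_0$. If $f$ is totally non-special, then $h$ is $C^\infty$ on a neighborhood of $x_0$.
\end{proposition}

\begin{proof}
We apply Proposition \ref{prop:web} to $\varphi=\Pi\circ h$, in a chart around $x_0$. This map takes values in $\Sigma$, and it is H\"older by Lemmas \ref{lem:holder} and \ref{lem:projection}.

An index $i$ consists of a number $j$, a vector $w$ from a fixed basis of $E_j$, and one scalar component of $G_{j,y}$. The plaque of $\mathcal W_j$ through $x$ is a graph over $E_j$. Let $\gamma_{i,x}$ be the curve through $x$ in this graph that lies over a line with velocity $w$. Let $G_{i,x}$ be the chosen component of $G_{j,h(x)}$, restricted to $\Sigma$.

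The map $h$ sends $\gamma_{i,x}$ into the plaque of $\mathcal W_j'$ through $h(x)$, and $\Pi$ preserves that plaque. This gives (a), for small $\delta$ and $\Omega$. Conditions (b) and (c) follow from (F3). For (d), let $\xi\ne0$ and let $v\ne0$ be tangent to $\Sigma$. Then $v\notin K_g(y_0)$, so by \eqref{eq:elliptic} there is $j$ with $\xi|_{E_j}\ne0$ and $v\notin E_j'$. Some basis vector of $E_j$ is not annihilated by $\xi$, and some component of $DG_{j,y_0}(y_0)v$ is nonzero. This gives (d).

So $\varphi$ is $C^\infty$ near $x_0$. A small stable disc around $x_0$ is sent by $h$ into $\Sigma$, where $\Pi$ is the identity. Hence $h=\varphi$ on that disc.

Now let $f$ be totally non-special. We show that $\ell=0$. Otherwise, Peano's theorem gives a nonconstant curve through $y_0$ tangent to $K_g$. It lies in the plaque of each $\mathcal W_j'$ through $y_0$. Applying $h^{-1}$, we get points $x_n\to x_0$, with $x_n\ne x_0$, that lie in the plaque of each $\mathcal W_j$ through $x_0$. Any limit of the unit vectors $(x_n-x_0)/|x_n-x_0|$ belongs to $\bigcap_jE_j=\{0\}$, which is absurd. So $\ell=0$, the set $\Sigma$ is open, and $h=\varphi$ near $x_0$.
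\end{proof}

\subsection{From one point to the whole manifold}

\begin{proposition}\label{prop:spread}
Let $h$ be a topological conjugacy between transitive $C^\infty$ Anosov endomorphisms $f$ and $g$.
\begin{enumerate}
\item If $h$ is $C^\infty$ on one stable disc, then it is uniformly $C^\infty$ along all local stable manifolds.
\item If $h$ is $C^\infty$ on a nonempty open set, then it is $C^\infty$ everywhere.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma\in\{s,u\}$. Put $T=\tilde f$ if $\sigma=s$, and $T=\tilde f^{-1}$ if $\sigma=u$. Let $B_\rho$ denote the closed ball of radius $\rho$ in $E^\sigma(\tx)$.

In the charts $\theta_{\tx}$ and $\theta_{T\tx}$ of (F2), the map $f$ (or its inverse branch along $\tx$, if $\sigma=u$) becomes a map $f_{\tx}$ fixing $0$. For small $\rho$ we have $\|Df_{\tx}\|\le\lambda<1$ on $B_\rho$. Define $g_{\ty}$ in the same way. The maps $f_{\tx}$ and $g_{\ty}^{-1}$ have uniformly bounded derivatives of each order on balls of fixed size. Let $L$ be a bound for $\|Dg_{\ty}^{-1}\|$.

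In these charts, $h$ becomes a family of continuous maps $h_{\tx}$. By uniform continuity, $|h_{\tx}|\le\eta$ on $B_\rho$, where $\eta=\eta(\rho)\to0$ as $\rho\to0$. If $\ty$ is the image of $\tx$ under $h$, then
\begin{equation}\label{eq:recursion}
h_{\tx}=g_{\ty}^{-1}\circ h_{T\tx}\circ f_{\tx}\qquad\text{on }B_\rho.
\end{equation}

\emph{Step 1: a contraction estimate.} Fix any $k$ with $\lambda^k(L+1)\le1/4$. We claim that for all small $\rho$ there is $C_*$, independent of $\tx$, with the following property. If $h_{T\tx}$ is $C^k$ on $B_\rho$, then so is $h_{\tx}$, and
\begin{equation}\label{eq:contraction}
\|D^kh_{\tx}\|\le\tfrac12\|D^kh_{T\tx}\|+C_*.
\end{equation}
All norms are sup norms on $B_\rho$.

Write $A=\|D^kh_{T\tx}\|$ and $A'=A/\eta+\rho^{-k}$. The Landau--Kolmogorov interpolation inequality on a ball gives
$$\|D^jh_{T\tx}\|\le C_k\big(\eta^{1-j/k}A^{j/k}+\eta\rho^{-j}\big)\le2C_k\,\eta\,(A')^{j/k},\qquad1\le j\le k.$$
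By scaling, $C_k$ does not depend on $\rho$.

Let $\psi=g_{\ty}^{-1}\circ h_{T\tx}$. In the chain rule for $D^k\psi$, the term containing $D^kh_{T\tx}$ has norm at most $LA$. Every other term contains at least two derivatives of $h_{T\tx}$, with orders adding up to $k$. For $\eta\le1$, these terms contribute at most
$$C_k'\eta^2A'=C_k'\eta A+C_k'\eta^2\rho^{-k},$$
where $C_k'$ does not depend on $\rho$. Take $\rho$ so small that $C_k'\eta\le1$. From now on constants may depend on $k$ and $\rho$. We obtain $\|D^k\psi\|\le(L+1)A+C$.

Next, the chain rule gives $\|D^k(\psi\circ f_{\tx})\|\le\lambda^k\|D^k\psi\|+C\|\psi\|_{C^{k-1}}$. Since $\psi$ is uniformly bounded, interpolation bounds the last term by $\lambda^k\|D^k\psi\|+C'$. Altogether $\|D^kh_{\tx}\|\le2\lambda^k(L+1)A+C_*$, which proves \eqref{eq:contraction}.

\smallskip
\emph{Step 2: stable leaves.} Let $\sigma=s$. Then $h_{\tx}$ depends only on $x_0$, and we write $h_{x_0}$. Let $D$ be a compact disc inside the stable disc on which $h$ is smooth. For small $\rho$, there is $A_0$ such that $\|D^kh_x\|\le A_0$ for all $x\in D$. By \eqref{eq:contraction},
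\begin{equation}\label{eq:bound}
\|D^kh_x\|\le\max(A_0,2C_*)\qquad\text{for all }x\in\textstyle\bigcup_{n\ge0}f^{-n}(D).
\end{equation}

This union is dense in $M$. To see it, take a point $z$ with dense forward orbit and a past $\tilde z$ of $z$. For arbitrarily large $n$, the point $f^n(z)$ is so close to the center of $D$ that $W^u_{loc}(\tilde f^n\tilde z)$ meets $D$. Pulling the intersection point back along $\tilde z$ gives a point of $f^{-n}(D)$ exponentially close to $z$. So the closure of the union contains all such $z$, and these are dense.

The map $h_x$ depends continuously on $x$ in the $C^0$ topology. By \eqref{eq:bound}, interpolation and the Arzel\`a--Ascoli theorem, every $h_x$ is $C^{k-1}$ on $B_\rho$, with uniform bounds. Since $k$ is arbitrarily large and every point is the center of a chart, this proves (1).

\smallskip
\emph{Step 3: unstable leaves.} Assume that $h$ is smooth on an open set, and let $O$ be an open ball with closure in that set. Let $\sigma=u$. For small $\rho$, the norm $\|D^kh_{\tx}\|$ is uniformly bounded when $x_0\in O$. By \eqref{eq:contraction}, it is uniformly bounded on the set of $\tx$ such that $x_{-n}\in O$ for some $n\ge0$.

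This set is dense in $M^f$. Indeed, the sets $\{\tx:x_{-l}\in O'\}$, with $O'$ open, form a basis of $M^f$, and by transitivity some forward orbit goes from $O$ to $O'$. As in Step 2, $h$ is uniformly $C^\infty$ along all local unstable manifolds. By (1), it is also uniformly $C^\infty$ along stable manifolds. Near any point, apply Theorem \ref{teo:journe} to the stable foliation and one branch foliation. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:b}]
Let $f$ be $u$-spanning. By Proposition \ref{prop:local}, $h$ is $C^\infty$ on a stable disc. It maps this disc homeomorphically onto an open subset of a stable leaf of $g$. By Sard's theorem, this restriction has a regular point, so $h^{-1}$ is $C^\infty$ on some stable disc of $g$. Applying Proposition \ref{prop:spread}(1) to $h$ and to $h^{-1}$ gives item (1).

If $f$ is totally non-special, then $h$ is $C^\infty$ on an open set. By Sard's theorem again, $h^{-1}$ is $C^\infty$ on some open set. Applying Proposition \ref{prop:spread}(2) to both maps gives item (2).
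\end{proof}

\section{Proof of Theorems \ref{teo:a} and \ref{teo:c}}\label{sec:proofac}

Let $\mathcal U\subset\mathcal A(M)$ be the set of totally non-special maps.

\begin{lemma}\label{lem:open}
The set $\mathcal U$ is $C^1$-open.
\end{lemma}

\begin{proof}
Let $f\in\mathcal U$. Each of the two defining conditions is witnessed by finitely many pasts of one point, and it survives small changes of their unstable directions. Fix a large $n$. If $f'$ is $C^1$-close to $f$, the first $n$ steps of each of these pasts continue to a nearby backward orbit of the same point under $f'$. Extend these orbits arbitrarily. By \eqref{eq:cone}, each new unstable direction is within $2C\vartheta^n+o(1)$ of the old one, as $f'\to f$.
\end{proof}

Theorem \ref{teo:a} follows from Theorem \ref{teo:b}(2), Lemma \ref{lem:open}, and the case $m=0$ of Theorem \ref{teo:c}. It remains to prove Theorem \ref{teo:c}.

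\subsection{Proof of Theorem \ref{teo:c}}

It suffices to prove the following local statement.

\begin{lemma}\label{lem:family}
Given a family $(f_t)$ in $\mathcal A(M)$ and a parameter $t_0$, there are a closed cube $J$ that is a neighborhood of $t_0$ in $[0,1]^m$, and a $C^2$ neighborhood $\mathcal V$ of the family, with the following property. Every $C^\infty$ family in $\mathcal V$ can be $C^\infty$-approximated by families that lie in $\mathcal U$ for all $t\in J$.
\end{lemma}

Indeed, cover $[0,1]^m$ by finitely many such cubes and perturb once for each of them. By Lemma \ref{lem:open}, each perturbation can be taken so small that it keeps what the earlier ones achieved and stays in all the neighborhoods $\mathcal V$.

\begin{proof}[Proof of Lemma \ref{lem:family}]
We will move $N$ unstable directions at one point independently of each other. The dependence on $t$ will be controlled by constants that do not depend on $N$, so a large $N$ leaves enough freedom.

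\smallskip
\emph{Step 1: choices.} Take $V$, $\mathcal N$ and $\vartheta$ from (F4), for the map $f_{t_0}$. Let $u=\dim E^u$, so that $1\le u\le d-1$. Choose $L\ge1$ such that, for all families in a fixed $C^2$ neighborhood of $(f_t)$, the following maps are locally $L$-Lipschitz in $t$ and in the space variable: the local inverse branches of $f_t$, and the map induced by $Df_t$ on the bundle of $u$-planes. Choose integers $R$ and $N$ with
\begin{equation}\label{eq:N}
R\ge4L^2/\vartheta,\qquad R^m\vartheta^{N-d+1}<1.
\end{equation}

Let $x$ be a non-periodic point of $f_{t_0}$. Since $f_{t_0}$ is a covering of degree at least two, there are $n\ge1$ and points $y_1,\dots,y_N\in f_{t_0}^{-n}(x)$ with distinct images under $f_{t_0}$. As $x$ is not periodic, $f_{t_0}^i(y_j)\ne y_l$ for all $j,l$ and $1\le i\le n$.

Fix a chart around each $y_j$. Let $U$ and $U^+$ be the unions of the open coordinate balls around the $y_j$ of radii $2\rho$ and $4\rho$. Choose $\rho$, and then $J$ and $\mathcal V$, so small that the following holds. The balls forming $U^+$ are disjoint, and for every family in $\mathcal V$ and every $t$ in a neighborhood of $J$:
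\begin{itemize}
\item $f_t\in\mathcal N$, and $f_t$ is injective on $U^+$;
\item there are points $y_j(t)$ within $\rho$ of $y_j$, smooth in $t$, with $f_t^n(y_j(t))=x$;
\item $f_t^i(y_j(t))\notin U^+$ for $1\le i\le n$.
\end{itemize}
From now on $(f_t)$ denotes any family in $\mathcal V$. The constants $C_1,C_2,\dots$ may depend on $N$ and $n$, but not on the index $i$ below.

\smallskip
\emph{Step 2: pasts that avoid $U$.} For $i\ge0$, partition $J$ into $R^{mi}$ equal subcubes, the cubes of \emph{generation} $i$, so that each partition refines the previous one. Fix $j$. We construct a backward orbit $z_0(t)=y_j(t),z_{-1}(t),\dots$ of $f_t$ such that $z_{-i}$ is smooth on each cube of generation $i$.

Suppose that $z_{-i+1}$ is defined, and let $Q$ be a cube of generation $i$. Over $Q$, the preimages of $z_{-i+1}(t)$ form at least two smooth branches. At the center of $Q$, at most one of them is in $U^+$. Let $z_{-i}$ be a branch that is outside $U^+$ there.

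On $Q$ we have $\operatorname{Lip}z_{-i}\le L(\operatorname{Lip}z_{-i+1}+1)$. So $\operatorname{Lip}z_{-i}\le C_1(2L)^i$, with $C_1$ uniform over $\mathcal V$. Since $R\ge2L$, the oscillation of $z_{-i}$ on $Q$ is at most $C_1\operatorname{diam}J$. We take $J$ so small that this is less than the distance from $U$ to the complement of $U^+$. Then
\begin{equation}\label{eq:avoid}
z_{-i}(t)\notin U\qquad\text{for all }t\in J\text{ and }i\ge1.
\end{equation}

Let $\sigma_j(t)$ be the unstable direction of $f_t$ at $y_j(t)$ for this past. By \eqref{eq:cone}, it is within $C\vartheta^i$ of $Df_t^iV(z_{-i}(t))$. On a cube of generation $i$, the latter is Lipschitz in $t$ with constant at most $C_2(2L)^{2i}$. By \eqref{eq:N}, it follows that
\begin{equation}\label{eq:osc}
\sigma_j\text{ has oscillation at most }C_3\vartheta^i\text{ on each cube of generation }i.
\end{equation}

\emph{Step 3: the perturbation.} Let $\chi$ be a smooth function on $\R^d$, supported in the open ball of radius $\rho$ and equal to $1$ near $0$. Let $\zeta(t)$ be a smooth cutoff, equal to $1$ on $J$ and supported where the $y_j(t)$ are defined. Let $\tau=(\tau_1,\dots,\tau_N)$ be a tuple of $d\times d$ matrices in a small ball around $0$. In the chart around $y_j$, set
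$$\phi_{t,\tau}(y)=y+\zeta(t)\,\chi(y-y_j(t))\,\tau_j\,(y-y_j(t)),$$
and let $\phi_{t,\tau}$ be the identity outside $U$. The families $f_{t,\tau}=f_t\circ\phi_{t,\tau}$ tend to $(f_t)$ in the $C^\infty$ topology as $\tau\to0$.

Let $t\in J$. The maps $f_{t,\tau}$ and $f_t$ agree at $y_j(t)$, and they agree together with their derivatives outside $U$. By \eqref{eq:avoid}, the past of $x$ through $y_j(t)$ built in Step 2 is also a past for $f_{t,\tau}$. By \eqref{eq:cone}, its unstable direction at $y_j(t)$ is still $\sigma_j(t)$. So its unstable direction at $x$ is
$$P_j(t,\tau)=Df_t^n(y_j(t))\,(I+\tau_j)\,\sigma_j(t).$$

\emph{Step 4: counting parameters.} Let $\mathrm{Gr}$ be the Grassmannian of $u$-planes in $T_xM$. Let $\mathcal B\subset\mathrm{Gr}^N$ be the set of tuples that lie in a common hyperplane or contain a common line. If $P(t,\tau)=(P_1,\dots,P_N)$ is not in $\mathcal B$, then $f_{t,\tau}\in\mathcal U$.

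For one plane, lying in a given hyperplane is a condition of codimension $u$, and containing a given line has codimension $d-u$. Hyperplanes and lines each depend on $d-1$ parameters. So $\mathcal B$ is the union of two smooth images of compact manifolds of dimension at most $\dim\mathrm{Gr}^N-(N-d+1)$. Hence its $\delta$-neighborhood has volume $O(\delta^{N-d+1})$.

For fixed $t$, the map $\tau\mapsto P(t,\tau)$ is a submersion. This holds uniformly in $t$, because the $\sigma_j(t)$ range over a compact Grassmannian. So the set of $\tau$ for which $P(t,\tau)$ is within $\delta$ of $\mathcal B$ has Lebesgue measure at most $C_4\delta^{N-d+1}$.

Suppose that $P(t,\tau)\in\mathcal B$ for some $t$ in a cube $Q$ of generation $i$, and let $t_Q$ be the center of $Q$. By \eqref{eq:osc} and $R^{-1}\le\vartheta$, the tuple $P(t_Q,\tau)$ is within $C_5\vartheta^i$ of $\mathcal B$. Summing over the cubes, the set of $\tau$ such that $P(t,\tau)\in\mathcal B$ for some $t\in J$ has outer measure at most
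$$C_6\,R^{mi}\,\vartheta^{i(N-d+1)}.$$
By \eqref{eq:N}, this tends to zero as $i\to\infty$. So for almost every small $\tau$, we have $f_{t,\tau}\in\mathcal U$ for all $t\in J$.
\end{proof}

\subsection{The hypotheses cannot be removed}\label{sec:examples}

Let $A$ be a non-invertible, non-expanding hyperbolic endomorphism of $\T^d$. Let $X$ be a small smooth periodic map with values in the unstable space of $A$. The map $x\mapsto Ax+X(x)$ is special, so it is conjugate to $A$ \cite{MoT}. One can choose $X$ so that the Jacobian at a fixed point differs from $\det A$, and then no conjugacy is a diffeomorphism. So Theorem \ref{teo:a} does not hold on all of $\mathcal A(\T^d)$.

Now let $f_0$ be a totally non-special map of a torus. Let $E_1$ and $E_2$ be expanding circle maps that are conjugate by a homeomorphism $h_0$ that is not $C^1$. The map $f_0\times E_1$ is $u$-spanning, and $\mathrm{id}\times h_0$ conjugates it to $f_0\times E_2$. So the condition on $K_f$ cannot be dropped from Theorem \ref{teo:b}(2).

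Finally, replace $E_1$ and $E_2$ by conjugate Anosov diffeomorphisms of $\T^2$ whose stable multipliers differ at some pair of corresponding periodic points. The products are non-special, but the conjugacy is not a diffeomorphism along stable leaves. So ``$u$-spanning'' cannot be weakened to ``non-special'' in Theorem \ref{teo:b}(1).

\end{document}
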